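\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Rd}{{\mathbb{R}^d}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title{Backward nonuniqueness for the parabolic $p$-Laplace and porous media equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that backward uniqueness fails for slow diffusion. Let $d\ge1$, $p>2$, $m>1$ and $T>0$. Each of the equations $\partial_tu=\divv(|\nabla u|^{p-2}\nabla u)$ and $\partial_tu=\Delta u^m$ in $(0,\infty)\times\Rd$ has a continuum of solutions which start from distinct compactly supported probability densities and coincide for all $t\ge T$. The difference of two solutions is treated as an approximate solution to a linear Fokker--Planck equation, for which the initial datum ahead of the free boundary acts as a boundary control. It also follows that, for the associated McKean--Vlasov equations (with $p\ge4$ in the first case), the law at time $T$ does not determine the initial law.\\
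{\bf MSC Codes:} 35K92, 35K65, 35A02, 35Q84, 93B05.\\
{\bf Keywords:} backward uniqueness, $p$-Laplacian, porous media equation, Fokker--Planck equation, Carleman estimate, free boundary.
\end{abstract}

\section{Introduction}\label{s1}

We study the Cauchy problems
\begin{align}
\partial_tu&=\divv(|\nabla u|^{p-2}\nabla u)\ \text{ in }(0,\infty)\times\Rd,&u(0)&=u_0,\label{PL}\\
\partial_tu&=\Delta u^m\ \text{ in }(0,\infty)\times\Rd,&u(0)&=u_0\ge0,\label{PM}
\end{align}
for $d\ge1$ and in the slow diffusion range $p>2$, $m>1$. Both are well posed forward in time. The {\it backward uniqueness problem} asks whether the present state also determines the past, that is, whether any two solutions satisfy
\begin{equation}\label{BU}
u(T)=v(T)\quad\Longrightarrow\quad u(0)=v(0).
\end{equation}

For uniformly parabolic equations whose coefficients are Lipschitz in time, \eqref{BU} is classical (see \cite{LM}, \cite{BT}, \cite{Gh}), and some regularity of the coefficients is necessary \cite{Mi}. For fast diffusion in a bounded domain, \eqref{BU} fails because solutions vanish in finite time (see \cite{DB}). Neither fact decides the slow diffusion case. There is no extinction in this case, while the classical proofs need a bound $\partial_ta\le Ca$ on the diffusion coefficient, and such a bound is violated at an advancing free boundary. We know of no earlier proof or disproof of \eqref{BU} for finite mass solutions to \eqref{PL} or \eqref{PM}.

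We prove that \eqref{BU} is false for both equations, in every dimension and for all $p>2$, $m>1$, even for initial data which are continuous probability densities with compact support (Theorem \ref{t5.1}). This follows from a more precise result, Theorem \ref{t4.1}. For \eqref{PL}, it says that every small radial perturbation of a Barenblatt profile inside its support can be completed outside the support so that the solution becomes {\it equal} to the Barenblatt solution in finite time. For \eqref{PM}, the same holds for mass preserving perturbations within the class of nonnegative solutions, with a slightly modified target.

The linearization step is in the spirit of the work of Barbu and R\"ockner \cite{BR}. Following \cite{BRR}, they freeze the solution in the coefficient of \eqref{PL}, read the result as a linear Fokker--Planck equation, and so attach to it the McKean--Vlasov equation
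\begin{equation}\label{MV}
\begin{aligned}
dX(t)&=\nabla(|\nabla u|^{p-2})(t,X(t))\,dt+\sqrt2\,|\nabla u(t,X(t))|^{\frac{p-2}2}d\mathcal W(t),\\
\mathcal L_{X(t)}&=u(t,x)dx.
\end{aligned}
\end{equation}
Their main tool is an energy estimate, with weight $|\nabla u|^{p-2}$, for the difference between $u$ and its translates. We take the Fokker--Planck point of view, and use a similar estimate, for the difference $w=u-v$ of two radial solutions. If $w$ has size $\delta$ in $L^2$, the weighted estimate shows that $w$ solves the Fokker--Planck equation
\begin{equation}\label{FP}
\partial_tw-\Delta(aw)+\divv(w\nabla a)=0,\qquad a=(p-1)|\nabla v|^{p-2},
\end{equation}
up to an error of order $\delta^{2-2/p}$. This is superlinear exactly when $p>2$.

The diffusion attached to \eqref{FP} illustrates the construction. A particle starting outside the support of $v$ rests until the free boundary reaches it. Hence an initial datum placed there enters the equation at a later time of our choice, as a boundary control would. We use a sequence of thin spherical shells. The datum in each shell cancels, up to a higher order error, the difference left by the previous ones, and the free boundary crosses all shells in finite time.

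Section \ref{s2} contains the nonlinear estimates. In Section \ref{s3} we prove the required control property by a Carleman estimate for the Kolmogorov equation dual to \eqref{FP}. The iteration is carried out in Section \ref{s4}, and the consequences are drawn in Section \ref{s5}. Alternating control and dissipation on shrinking time intervals is an idea of Lebeau and Robbiano \cite{LR}, and a superlinear iteration of this kind is used for bilinear control in \cite{ACU}. Controllability of slow diffusion by {\it external} controls was studied in \cite{CDDM} and, near the Barenblatt solution, in \cite{Ge}. Our solutions solve the unforced equations. For \eqref{PM} we also rely on the free boundary regularity theorem of Kienzler, Koch and V\'azquez \cite{KKV}.

\medskip\noindent{\bf Notations.} $B_\rho$ is the open ball of radius $\rho$ centered at $0$. Radial functions are identified with functions of $r=|x|$. We set $d\varrho=r^{d-1}dr$ and write $(\cdot,\cdot)$ and $|\cdot|_2$ for the scalar product and the norm of $L^2((0,R);\varrho)$, where $R$ is fixed in Section \ref{s2}. The supremum norm is $|\cdot|_\infty$, and $p'=p/(p-1)$. The letters $C,c$ denote positive constants which depend only on $d$ and $p$ (or $m$) and may change from line to line. Finally, $\mathcal W$ is a $d$-dimensional Brownian motion and $\mathcal L_X$ is the law of $X$.

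\section{Radial solutions to the Cauchy problems \eqref{PL} and \eqref{PM}}\label{s2}

The two equations will be treated together. We put $m=p-1$ and
\begin{gather*}
(k,\iota)=(p,0)\ \text{ for \eqref{PL}},\qquad(k,\iota)=(2,1)\ \text{ for \eqref{PM}},\\
q=\frac k{k-1},\qquad\beta=\frac1{d(p-2)+k},\qquad\kappa=\frac{p-2}p,\qquad F(s)=|s|^{p-2}s.
\end{gather*}

We use the following standard facts (see \cite{DB} and \cite[Section 2]{BR} for \eqref{PL}, and \cite{V} for \eqref{PM}). Let $u_0$ have compact support and be Lipschitz in the case of \eqref{PL}, continuous and nonnegative in the case of \eqref{PM}. Then there is a unique weak solution $u$. It is bounded and continuous, conserves mass, obeys the comparison principle, and is radial if $u_0$ is. On $(0,1)\times\Rd$ one has $\nabla u\in L^\infty$ and $\partial_tu\in L^2$ for \eqref{PL}, and $\nabla u^m\in L^2$ for \eqref{PM}. Comparison with the explicit solutions
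\begin{equation}\label{barrier}
c\,\big(|x-x_0|^k/(2-t)\big)^{\frac1{p-2}},\qquad x_0\in\Rd,
\end{equation}
shows that
\begin{equation}\label{speed}
\supp u(t)\subset\{x;\ \dist(x,\supp u_0)\le C|u_0|_\infty^{(p-2)/k}\},\qquad t\in[0,1].
\end{equation}
We denote by $\cB$ the Barenblatt solution
\[
\cB(t,x)=c\,\zeta_0(t)^{-d}\big(1-(|x|/\zeta_0(t))^q\big)_+^{\frac{k-1}{p-2}},\qquad\zeta_0(t)=(1+t)^\beta .
\]

A datum $u_0$ as above, and its solution, will be called {\it admissible} if $u_0$ is radial, vanishes outside $B_2$, and $|u_0|_\infty\le|\cB(0)|_\infty+1$. By \eqref{speed} we can fix $R\ge4$ such that all admissible solutions are supported in $B_{R-1}$ for $t\le1$. The {\it profile} of $u$ is the function on $[0,1]\times[0,R]$ given by
\[
U=u\ \text{ for \eqref{PL}},\qquad U(t,r)=r^{1-d}\int_0^ru(t,\sigma)\sigma^{d-1}d\sigma\ \text{ for \eqref{PM}}.
\]
Let $\cV$ be the space of Lipschitz functions $Y$ on $[0,R]$, with $Y(0)=0$ in the case of \eqref{PM}, and set
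\[
DY=Y_r+\iota\,\frac{d-1}r\,Y.
\]
Thus $DU=u_r$ for \eqref{PL}, while $DU=u$ and $U_t=(u^m)_r$ for \eqref{PM}. In both cases $U(t)\in\cV$, $DU$ is bounded, $U_t\in L^2(dt\,d\varrho)$, and
\begin{equation}\label{weak}
(U_t,Y)+(F(DU),DY)=0,\qquad\forall\,Y\in\cV,\ \text{a.e. }t\in(0,1).
\end{equation}
In particular, $U$ does not depend on $t$ in a rectangle where $DU=0$. From now on, $U$ and $V$ are the profiles of admissible solutions $u$ and $v$.

\begin{proposition}\label{p2.1}
Let $W=U-V$ and $\Theta=|DU|+|DV|$. Then, for $0\le t_0\le t\le1$,
\begin{equation}\label{energy}
|W(t)|_2^2+c\int_{t_0}^t\!\int_0^R\Theta^{p-2}|DW|^2d\varrho\,ds\le|W(t_0)|_2^2 .
\end{equation}
Moreover, the linearization error $E(U,V)=F(DU)-F(DV)-F'(DV)DW$ satisfies
\begin{equation}\label{error}
\Big(\int_{t_0}^1\!\int_0^R|E(U,V)|^{p'}d\varrho\,dt\Big)^{1/p'}\le C|W(t_0)|_2^{1+\kappa}.
\end{equation}
\end{proposition}

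\begin{proof}
Subtract the identities \eqref{weak} for $U$ and $V$ and take $Y=W(t)$. Since $(F(DU)-F(DV))DW\ge c\,\Theta^{p-2}|DW|^2$, we get \eqref{energy}.

Next, $|E(U,V)|\le C\Theta^{p-3}|DW|^2$ where $\Theta>0$. This follows from Taylor's formula if $|DW|\le\Theta/4$, and from $|E(U,V)|\le C\Theta^{p-1}$ otherwise. As $|DW|\le\Theta$, we obtain $|E(U,V)|^{p'}\le C\Theta^{p-2}|DW|^2$. Now \eqref{error} follows from \eqref{energy}, because $2/p'=1+\kappa$.
\end{proof}

The proof of \eqref{energy} also gives uniqueness for \eqref{weak}. Hence, {\it as long as $DU$ and $DV$ have disjoint supports, $U+V$ is the solution to \eqref{weak} with datum $U(0)+V(0)$.}

For an interval $I\subset[0,1]$, $\sigma\in[\frac12,3]$ and $Y=Y(t,r)$, we set
\[
Q(\sigma)=\sup_{t\in I}\int_\sigma^RY^2d\varrho+\int_I\int_\sigma^R|DY|^pd\varrho\,dt .
\]
On $(\sigma,R)$ we have $\|Y(t)\|_{L^\infty}\le C(\|Y(t)\|_{L^2}+\|DY(t)\|_{L^p})$. Writing $|Y|^p=|Y|^{p-2}Y^2$, we infer that
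\begin{equation}\label{GN}
\int_I\int_\sigma^R|Y|^pd\varrho\,dt\le C\,Q(\sigma)^{1+\kappa}\qquad\text{if }Q(\sigma)\le1 .
\end{equation}
The next lemma is an instance of the local energy method (see \cite{ADS}).

\begin{lemma}\label{l2.2}
Let $I=[t_0,t']\subset[0,1]$, $\rho\in[\frac12,2]$ and $|U(t_0)-V(t_0)|_2\le\delta$. Assume that $DV=0$ on $I\times(\rho,R)$ and $DU(t_0)=0$ on $(\rho,R)$. If $\delta\le c$, then $DU=0$ on $I\times(\rho+\delta^{\kappa/p},R)$.
\end{lemma}

\begin{proof}
Let $W=U-V$ and $Y=W-W(t_0)$. For $r>\rho$ we have $DY=DW=DU$, so $Q(\rho)\le C\delta^2$ by \eqref{energy}. Given $\rho\le\sigma<\sigma'\le3$, test the equation for $W$ with $\xi Y$, where $\xi$ increases linearly from $0$ to $1$ on $[\sigma,\sigma']$ and is constant elsewhere. By H\"older's inequality and \eqref{GN},
\[
Q(\sigma')\le\frac C{\sigma'-\sigma}\int_I\int_\sigma^R|DY|^{p-1}|Y|\,d\varrho\,dt\le\frac C{\sigma'-\sigma}\,Q(\sigma)^{1+\kappa/p}.
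\]
Stampacchia's iteration lemma gives $Q(\rho+C\delta^{2\kappa/p})=0$.
\end{proof}

We now describe the solutions around which we linearize. A direct computation shows that, for the profile $V$ of $\cB$, the coefficient $a=F'(DV)$ has the form
\begin{equation}\label{reg}
\begin{gathered}
a(t,r)=\alpha(t,z)\,r^{2-q}\,(\zeta(t)^q-r^q)_+,\qquad z=(r/\zeta(t))^q,\\
(p-2)\,\zeta'(t)=q\,\alpha(t,1)\,\zeta(t),
\end{gathered}
\end{equation}
with $\zeta=\zeta_0$ and $\alpha=\alpha_0:=\frac{(p-2)\beta}{q(1+t)}$. We call $V$ {\it regular on} $[t_0,1]$, where $t_0\le\frac12$, if $a=F'(DV)$ satisfies \eqref{reg} for $t\in[t_0,1]$, with smooth functions $\alpha,\zeta$ such that
\begin{equation}\label{close}
\|\alpha-\alpha_0\|_{C^{12}([t_0,1]\times[0,1])}+\|\zeta-\zeta_0\|_{C^{12}([t_0,1])}\le\eps_0 .
\end{equation}
Here $\eps_0=\eps_0(d,p)$ is fixed so small that \eqref{close} implies $\alpha\ge\alpha_0/2$, $\zeta'\ge\zeta_0'/2$ and $\frac34\le\zeta\le\frac32$. For such a $V$ we introduce the weak seminorms
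\[
[Y]_t=\sup\Big\{\Big|\int_0^{\zeta(t)}Y\,r^\iota\psi_1(z)\,d\varrho\Big|;\ \psi_1\in C_0^\infty(0,1),\ \|\psi_1\|_{C^8}\le1\Big\}.
\]

\begin{lemma}\label{l2.3}
There is an integer $M=M(d,p)\ge1$ such that, for $V$ regular on $[t_0,1]$, $t\in[t_0,1]$, $0<\lambda\le\frac18$ and $Y\in\cV$,
\[
\int_0^{\zeta(t)-\lambda}Y^2d\varrho\le C\lambda\,(a(t)DY,DY)+C\lambda^{-M}[Y]_t^2 .
\]
\end{lemma}

\begin{proof}
Cover $[\lambda,\zeta(t)-\lambda]$ by subintervals $J$ of length $\lambda$ with bounded overlap. On each $J$ the values of $r$ are comparable, and $a\ge c\lambda$ because $0\le2-q<1$. We apply Poincar\'e's inequality to $r^{\iota(d-1)}Y$, whose derivative is $r^{\iota(d-1)}DY$, taking the mean against a smooth bump function supported in $J$. This gives
\[
\int_JY^2d\varrho\le C\lambda^2\int_J|DY|^2d\varrho+C\lambda^{-C}[Y]_t^2,
\]
and we sum over $J$. Near the origin, Hardy's inequality for \eqref{PL} and the Cauchy--Schwarz inequality for \eqref{PM} give
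\[
\int_0^\lambda Y^2d\varrho\le C\int_\lambda^{2\lambda}Y^2d\varrho+C\lambda^q\int_0^{2\lambda}r^{2-q}|DY|^2d\varrho .
\]
Since $q>1$ and $r^{2-q}\le Ca$ on $(0,2\lambda)$, the lemma follows.
\end{proof}

\section{Estimates for the Kolmogorov equation}\label{s3}

Throughout this section $V$ is regular on $[t_0,1]$. By \eqref{close}, the constants do not depend on $V$ or $t_0$. The backward Kolmogorov equation dual to the linearization of \eqref{weak} is
\begin{equation}\label{dual}
(\chi_t,Y)=(aD\chi,DY),\qquad\forall\,Y\in\cV .
\end{equation}
For $r<\zeta(t)$ it reads $\chi_t+r^{1-d}(r^{d-1}a\chi_r)_r=0$ in the case of \eqref{PL}, and $\chi_t+(aD\chi)_r=0$ in the case of \eqref{PM}. The substitution $\chi=r^\iota\psi(t,z)$ turns both equations into
\begin{equation}\label{K}
\psi_t+A\psi_{zz}+b\psi_z+b_0\psi=0,\qquad0\le z\le1,
\end{equation}
where, with $\bar\alpha=(1-z)\alpha$,
\[
A=q^2z\bar\alpha,\qquad b=q(d+2\iota)\bar\alpha+q^2z\bar\alpha_z-qz\,\zeta'/\zeta,\qquad b_0=2\iota d\,\bar\alpha_z .
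\]
By \eqref{reg},
\begin{equation}\label{dim}
2b(t,i)=n_iA_z(t,i)\ \ (i=0,1),\qquad n_0=\frac{2(d+2\iota)}q,\quad n_1=\frac{2(p-1)}{p-2}.
\end{equation}
Thus $A$ vanishes at both endpoints, while $b(t,0)\ge c$ and $b(t,1)\le-c$.

Let $\cK(t')$ be the space of solutions to \eqref{K} on $[t_0,t']\times[0,1]$ whose derivatives $\partial_t^i\partial_z^j\psi$, $2i+j\le6$, are continuous. We denote by $\|\psi\|$ the sum of the supremum norms of these derivatives. Since the drift points inward, the maximum principle holds without boundary conditions:
\begin{equation}\label{max}
|\psi(t)|_\infty\le C|\psi(s)|_\infty,\qquad t_0\le t\le s\le t'.
\end{equation}
To $\psi\in\cK(t')$ we associate the function
\begin{equation}\label{chi}
\chi(t,r)=\begin{cases}r^\iota\psi(t,(r/\zeta(t))^q),&r\le\zeta(t),\\ r^\iota\psi(\zeta^{-1}(r),1),&\zeta(t)<r\le\zeta(t'),\\0,&r>\zeta(t').\end{cases}
\end{equation}
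It is Lipschitz for $r\le\zeta(t')$, with constant $C\|\psi\|$. If $\psi(t',1)=0$, then it is Lipschitz on $[t_0,t']\times[0,R]$, it satisfies $|D\chi|\le C\|\psi\|$, and it solves \eqref{dual}. Indeed, $\chi_t=a=0$ for $r>\zeta(t)$, and integration by parts on $(0,\zeta(t))$ produces no boundary terms.

The next lemma is a time dependent version of a result of Ethier \cite{E}.

\begin{lemma}\label{l3.1}
For $t'\in(t_0,1]$ and $\psi_1\in C^8([0,1])$ there is $\psi\in\cK(t')$ with $\psi(t')=\psi_1$ and $\|\psi\|\le C\|\psi_1\|_{C^8}$.
\end{lemma}

\begin{proof}
Let $1/h$ be a large integer and set
\[
\lambda^+=h^{-2}A+h^{-1}(1-z)b,\qquad\lambda^-=h^{-2}A-h^{-1}zb .
\]
These functions are nonnegative by the signs of $b$ at the endpoints, and $\lambda^+(t,1)=\lambda^-(t,0)=0$. Hence
\[
L_jf(z)=\lambda^+(t,z+jh)\big(f(z+h)-f(z)\big)-\lambda^-(t,z)\big(f(z)-f(z-h)\big)
\]
is the generator of a Markov chain on $\{0,h,\dots,1-jh\}$. If $\nabla_h$ is the forward difference quotient, then $\nabla_hL_j=(L_{j+1}+c_j)\nabla_h$, where
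\[
c_j=\lambda^+(t,z+(j+1)h)-\lambda^+(t,z+jh)-\lambda^-(t,z+h)+\lambda^-(t,z).
\]
The terms of $c_j$ which contain $A$ form a second order difference quotient. So, for $j\le8$, $c_j$ and its difference quotients up to order $8$ are bounded uniformly in $h$.

Let $\psi^h$ solve the linear system $(\partial_t+L_0+b_0)\psi^h=0$, $\psi^h(t')=\psi_1$. Then
\[
|(\partial_t+L_j)\nabla_h^j\psi^h(t)|_\infty\le C\sum_{i\le j}|\nabla_h^i\psi^h(t)|_\infty,\qquad j\le8 .
\]
The maximum principle and Gronwall's lemma bound $\nabla_h^j\psi^h$, $j\le8$, by $C\|\psi_1\|_{C^8}$. The same bound follows for $\partial_t\nabla_h^j\psi^h$, $j\le6$. By the Arzel\`a--Ascoli theorem, a subsequence converges, with its difference quotients up to order $6$, to a solution of \eqref{K}. The time derivatives are estimated from the equation.
\end{proof}

The main result of this section is that the values of $\psi$ on the free boundary control $\psi$ everywhere, with a H\"older exponent independent of the observation time.

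\begin{theorem}\label{t3.2}
There is $\theta=\theta(d,p)\in(0,1)$ with the following property. Let $I=[t'-\tau,t']\subset[t_0,1]$ and $\psi\in\cK(t')$. If $\|\psi\|\le1$ and $|\psi(t,1)|\le\eps\le1$ for $t\in I$, then
\[
|\psi(t)|_\infty\le e^{C/\tau^2}\eps^\theta,\qquad t_0\le t\le t'-\tau .
\]
\end{theorem}

\begin{proof}
We may assume that $\eps>0$. Put $\eps_1=\tau^{-2}\eps^{1/4}$. By interpolation, $|\psi_t(t,1)|\le C\tau^{-1}\eps^{1/2}$ on $I$.

For \eqref{PM} we set $\omega=\psi-\psi(t,1)$ and $\bar b=b$. For \eqref{PL} we set $\omega=\psi_z-\psi_z(t,1)$ and $\bar b=b+A_z$. In the latter case $b_0=0$, so $\psi_z(t,1)=-\psi_t(t,1)/b(t,1)$, and a second interpolation gives $|\psi_z(t,1)|+|\psi_{zt}(t,1)|\le C\eps_1$. By \eqref{K}, respectively its $z$-derivative, in both cases
\[
|\omega_t+A\omega_{zz}+\bar b\omega_z|\le C(|\omega|+\eps_1)\ \text{ on }I\times[0,1],\qquad\omega(t,1)=0 .
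\]
By \eqref{dim}, $2\bar b(t,i)=\bar n_iA_z(t,i)$, where $\bar n_i=n_i$ for \eqref{PM} and $\bar n_i=n_i+2$ for \eqref{PL}. Therefore
\[
\nu:=\bar n_1-1>0,\qquad\mu:=(\bar n_0-1)/2\ge1 .
\]

We pass to the variable
\[
y=\frac1{L(t)}\int_z^1A(t,\sigma)^{-1/2}d\sigma,\qquad L(t)=\int_0^1A(t,\sigma)^{-1/2}d\sigma .
\]
Here $c\le L\le C$, $y_t$ is bounded, $1-z$ is comparable to $y^2$, and $z$ is comparable to $(1-y)^2$. Moreover, $Ay_z^2=L^{-2}$, and Taylor expansion at the two endpoints gives
\[
Ay_{zz}+\bar by_z=\frac{A_z/2-\bar b}{L\sqrt A}=\frac1{L^2}\Big(\frac\nu y-\frac{2\mu}{1-y}\Big)+O(1).
\]
We take a primitive of $L^{-2}$ as the new time, again denoted by $t$, so that $I$ becomes $[-\tau_1,\tau_1]$ with $c\tau\le\tau_1\le C\tau$. In the new variables,
\[
\Big|\omega_t+\omega_{yy}+\Big(\frac\nu y-\frac{2\mu}{1-y}\Big)\omega_y\Big|\le C(|\omega_y|+|\omega|+\eps_1),
\]
and $|\omega|\le Cy^2$, $|\omega_y|\le Cy$, $|\omega_t|\le C$.

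Let $\vartheta\in C_0^\infty(-\tau_1,\tau_1)$ satisfy $0\le\vartheta\le1$, $|\vartheta'|\le C/\tau$, and $\vartheta=1$ for $|t|\le\tau_1/2$. For $f=\vartheta(t)(1-y)^\mu\omega$ and
\[
\mathcal Pf=f_t+f_{yy}+\frac\nu yf_y-\frac{\mu(\mu-1)}{(1-y)^2}f
\]
we obtain
\begin{equation}\label{Pf}
|\mathcal Pf|\le C\Big(|f_y|+\frac{|f|}{y(1-y)}+\eps_1+|\vartheta'|\Big).
\end{equation}
For $s\ge1$ we set
\[
\Phi=s\Big(\frac{(2-y)^2}2-\frac{12t^2}{\tau_1^2}\Big),\qquad\vf=e^\Phi f .
\]
Double integrals in this proof are taken over $(-\tau_1,\tau_1)\times(0,1)$.

\begin{claim}\label{c1}
We have
\[
4s\iint\vf_y^2+4s^3\iint\vf^2\le\iint(e^\Phi\mathcal Pf+\Phi_t\vf)^2 .
\]
\end{claim}

\noindent{\it Proof of Claim \ref{c1}.} Let $S=-\Phi_y=s(2-y)$ and
\[
\Gamma=2S+\frac\nu y,\qquad\Pi=S^2+\frac{\nu S}y+\frac\nu{2y^2}-\frac{\mu(\mu-1)}{(1-y)^2}.
\]
Then $e^\Phi\mathcal Pf+\Phi_t\vf=P_1+P_2$, where
\[
P_1=\vf_{yy}+\Pi\vf,\qquad P_2=\vf_t+\Gamma\vf_y+\tfrac12\Gamma'\vf .
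\]
We have $(P_1+P_2)^2\ge2P_1P_2$ and the identity
\begin{gather*}
2P_1P_2=(\Pi\vf^2-\vf_y^2)_t+J_y-2\Gamma'\vf_y^2+(\tfrac12\Gamma'''-\Pi'\Gamma)\vf^2,\\
J=2\vf_y\vf_t+\Gamma\vf_y^2+\Gamma'\vf\vf_y+(\Pi\Gamma-\tfrac12\Gamma'')\vf^2 .
\end{gather*}
We integrate it over $(-\tau_1,\tau_1)\times(\sigma,1-\sigma)$ and let $\sigma\to0$. The time derivative contributes nothing. As $y\to0$, we have $\vf=O(y^2)$, $\vf_y=O(y)$ and $\vf_t=O(1)$, so $J=O(y)$. As $y\to1$, $\vf$ and $\vf_t$ are $O((1-y)^\mu)$ and $\vf_y$ is bounded. Hence all terms of $J$ tend to zero there, except possibly $\Gamma\vf_y^2\ge0$. (The singular part of $\Pi$ at $y=1$ is absent if $\mu=1$.)

Each of the four terms of $\Pi$ is nonincreasing in $y$, and $(S^2)'\le-2s^2$. Since $\Gamma\ge2s$, we get $-\Pi'\Gamma\ge4s^3$. Finally, $-2\Gamma'=4s+2\nu y^{-2}$ and $\frac12\Gamma'''=-3\nu y^{-4}$. By Hardy's inequality
\[
\int_0^1y^{-2}\vf_y^2\,dy\ge\frac94\int_0^1y^{-4}\vf^2dy,
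\]
the contributions of $2\nu y^{-2}$ and $-3\nu y^{-4}$ have a nonnegative sum. The claim follows.

\medskip\noindent{\it Proof of Theorem \ref{t3.2} (continued).} We have $\Phi\le2s$ everywhere, $\Phi\le-s$ on the support of $\vartheta'$, and $\Phi\ge0$ for $|t|\le\tau_1/5$. Since $\vf$ vanishes at $y=0$ and $y=1$, Hardy's inequality bounds the $L^2$ norm of $\vf/(y(1-y))$ by a multiple of that of $\vf_y$. So, by \eqref{Pf}, the right-hand side in Claim \ref{c1} is at most
\[
C\iint\big(\vf_y^2+s^2\tau^{-2}\vf^2\big)+Ce^{4s}\eps_1^2+C\tau^{-2}e^{-2s}.
\]
The integral is absorbed on the left if $s\ge s_0:=C\tau^{-2}$. The choice $s=s_0+\frac1{12}\log\frac1\eps$ shows that, at some time $t_*$ with $|t_*|\le\tau_1/5$,
\[
\int_0^1(1-y)^{2\mu}\omega(t_*,y)^2dy\le e^{C/\tau^2}\eps^{1/6}.
\]
As $|\omega_y|\le C$, the left-hand side is at least $c|\omega(t_*)|_\infty^{2\mu+3}$. Returning to $\psi$, by an integration in $z$ in the case of \eqref{PL}, we find a time in $I$ at which $|\psi|_\infty\le e^{C/\tau^2}\eps^\theta$, where $\theta=1/(12\mu+18)$. It remains to apply \eqref{max}.
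\end{proof}

By duality we obtain a control placed ahead of the free boundary. Given $\tau>0$, we write
\begin{equation}\label{grid}
t_i=t_0+i\tau,\qquad r_i=\zeta(t_i),\qquad\text{so that }c\tau\le r_{i+1}-r_i\le C\tau .
\end{equation}

\begin{proposition}\label{p3.3}
There is an integer $N=N(d,p)\ge1$ with the following property. Let $t_4\le1$ and $\ell\in(0,1)$, and let $W_0$ vanish for $r>r_1$, with $|W_0|_2\le\delta$. Then there is $K\in C^2([0,R])$, supported in $[r_3,r_4]$, such that $\|K\|_{C^2}\le e^{C/\tau^2}\ell^{-N}\delta$ and
\[
|(W_0+K,\chi(t_0))|\le\ell\delta\|\psi\|,\qquad\forall\,\psi\in\cK(t_4).
\]
\end{proposition}

\begin{proof}
Let $H=H_0^3(r_3,r_4)$, and let $\mathcal O\psi\in H^*$ be the functional $(\cdot,\chi(t_0))$. Assume that $\|\psi\|=1$ and put $\eps=\sup_{[t_3,t_4]}|\psi(\cdot,1)|$. By \eqref{chi}, the values of $\chi(t_0)$ on $[0,r_1]$ involve $\psi$ only at times $t\le t_1$. So Theorem \ref{t3.2} and Young's inequality give
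\[
|(W_0,\chi(t_0))|\le\delta e^{C/\tau^2}\eps^\theta\le\delta\Big(\frac\ell2+\Lambda_1\eps\Big),\qquad\Lambda_1=e^{C/\tau^2}\ell^{-1/\theta}.
\]
Again by \eqref{chi}, $\eps\le C\sup_{[r_3,r_4]}|\chi(t_0)|$. Testing the Lipschitz function $\chi(t_0)$ against bump functions of unit mass and width $\lambda\le c\tau$, we get $\eps\le C(\lambda+\lambda^{-4}\|\mathcal O\psi\|_{H^*})$. We take $\lambda=c\tau\ell/\Lambda_1$. By homogeneity, for all $\psi\in\cK(t_4)$,
\[
|(W_0,\chi(t_0))|\le\ell\delta\|\psi\|+\Lambda\delta\|\mathcal O\psi\|_{H^*},\qquad\Lambda=e^{C/\tau^2}\ell^{-N}.
\]
Apply the Hahn--Banach theorem on the graph of $\mathcal O$ in $\cK(t_4)\times H^*$. Since $H$ is reflexive, it gives $K\in H$ with $\|K\|_H\le\Lambda\delta$ and a functional $l$ of norm at most $\ell\delta$ such that $(W_0,\chi(t_0))=l(\psi)-(K,\chi(t_0))$. Extended by zero, $K$ is of class $C^2$ and $\|K\|_{C^2}\le C\|K\|_H$.
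\end{proof}

\begin{remark}
The splitting into $P_1$ and $P_2$ is the usual one in Carleman estimates (see \cite{FI}, and \cite{CMV} for degenerate operators). Control through a degenerate endpoint is studied in \cite{Gu} for time independent coefficients. For $v=\cB$, equation \eqref{K} separates into Jacobi polynomials. The general form of Theorem \ref{t3.2} is needed for \eqref{PM}, where we change the reference solution at every step in order to keep the data nonnegative.
\end{remark}

\section{Solutions which merge in finite time}\label{s4}

\begin{theorem}\label{t4.1}
For every $\eps\in(0,\frac12)$ there are $\delta_0\in(0,\eps)$ and an admissible solution $v$ with the following properties.
\begin{itemize}
\item[\rm(i)] $v(0)=\cB(0)$ in $B_1$ and $0\le v(0)\le\eps$ outside $B_1$. In the case of \eqref{PL}, $v=\cB$.
\item[\rm(ii)] Let $w$ vanish outside $B_1$, let $|w|_\infty\le\delta_0$, and let $\cB(0)+w$ be admissible. In the case of \eqref{PM}, assume also that $\int w\,dx=0$. Then there is an admissible solution $u$ such that $u(0)=\cB(0)+w$ in $B_1$, $|u(0)|\le\eps$ outside $B_1$, and
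\[
u(t)=v(t),\qquad\forall\,t\ge\tfrac12 .
\]
\end{itemize}
\end{theorem}

In the case of \eqref{PM}, the proof uses the following result \cite[Theorem 1]{KKV}. We state it for the pressure $P=\frac m{m-1}u^{m-1}$, which solves $P_t=(m-1)P\Delta P+|\nabla P|^2$ where it is positive.

\begin{proposition}[Kienzler--Koch--V\'azquez]\label{p4.2}
There is $\sigma_0=\sigma_0(d,m)>0$ with the following property. Let $P$ be the pressure of a nonnegative solution to the porous media equation in $(-1,0]\times B_1$, and let $(0,0)$ be a free boundary point. Assume that, for some $\sigma\le\sigma_0$,
\[
(t+x_d-\sigma)_+\le P\le(t+x_d+\sigma)_+\quad\text{in }(-1,0]\times B_1 .
\]
Then every space-time derivative of order $j\ge0$ of $\nabla(P-t-x_d)$ is bounded by $C(d,m,j)\,\sigma$ on $\{P>0\}\cap((-\frac12,0]\times B_{1/2})$.
\end{proposition}

\noindent{\it Proof of Theorem \ref{t4.1}.} We first describe one step of the construction. With $M$ and $N$ as in Lemma \ref{l2.3} and Proposition \ref{p3.3}, define $\gamma>0$ and $n$ by
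\[
(1-(N+1)\gamma)\Big(1+\frac\kappa p\Big)=1+\gamma,\qquad n=6+16(M+1)(2N+3).
\]
Let $\delta>0$ be small, depending only on $d$ and $p$, and put
\begin{equation}\label{param}
\tau=\Big(\log\frac1\delta\Big)^{-1/3},\qquad\eta=\delta^{1-(N+1)\gamma}.
\end{equation}
Then $\delta\le\eta\le\delta^{1/2}$ and $\eta^{1+\kappa/p}=\delta^{1+\gamma}$. As $\delta\to0$, both $e^{C/\tau^2}$ and $\tau^{-C}$ grow more slowly than any negative power of $\delta$. We use this repeatedly.

Let $V$ be regular on $[t_0,1]$, and assume, in the notation \eqref{grid}, that $t_n\le\frac12$. Let $u(0)$ and $v(0)$ be bounded by $|\cB(0)|_\infty+\frac12$, and suppose that
\begin{gather}
DU=DV=0\ \text{ and }\ U=V\quad\text{on }[0,t_0]\times(r_1,R),\label{H1}\\
|U(t_0)-V(t_0)|_2\le\delta .\label{H2}
\end{gather}
Let $K$ be given by Proposition \ref{p3.3} for $W_0=U(t_0)-V(t_0)$ and $\ell=\delta^\gamma$. Then $\|K\|_{C^2}+|DK|_\infty\le\eta$.

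For \eqref{PL} we set $\widehat K=K$ and $g=0$. For \eqref{PM} we set $\widehat K=DK$, and we let $g$ be the continuous function which equals $\eta$ on $[r_3,r_4]$, vanishes outside $[r_2,r_5]$ and is affine in between. In both cases $K$ is the profile of $\widehat K$, and for \eqref{PM} we have $g+\widehat K\ge0$. Hence
\begin{equation}\label{new}
\wt u(0)=u(0)+g+\widehat K,\qquad\wt v(0)=v(0)+g
\end{equation}
are admissible data. Let $\wt U,\wt V$ be the profiles of their solutions. Note that $\wt v$ does not depend on $u$.

\begin{claim}\label{c2}
For every $t\in[t_6,1]$,
\begin{equation}\label{C1}
D\wt U=D\wt V=0\ \text{ and }\ \wt U=\wt V\quad\text{on }[0,t]\times(\zeta(t)+\delta^c,R).
\end{equation}
Moreover,
\begin{equation}\label{C2}
|\wt U(t_n)-\wt V(t_n)|_2\le\delta^{1+\gamma/4}.
\end{equation}
\end{claim}

\begin{proof}
{\it Supports.} Let $Z^1,Z^2$ be the profiles of the solutions with data $g+\widehat K$ and $g$. By \eqref{speed}, $DZ^1$ and $DZ^2$ are supported in $(r_1,r_6)$ for $t\le1$. In view of \eqref{H1},
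\begin{equation}\label{sum}
\wt U=U+Z^1,\qquad\wt V=V+Z^2\qquad\text{for }t\le t_0 .
\end{equation}
Since $|Z^i(t_0)|_2\le|Z^i(0)|_2\le C\eta$, it follows that
\begin{equation}\label{size}
|\wt U(t_0)-V(t_0)|_2+|\wt V(t_0)-V(t_0)|_2\le C\eta .
\end{equation}
We apply Lemma \ref{l2.2} to the pairs $(\wt U,V)$ and $(\wt V,V)$, with $I=[t_0,t]$ and $\rho=\zeta(t)$. Together with \eqref{sum}, it gives the first part of \eqref{C1}. In that rectangle $\wt U$ and $\wt V$ do not depend on time, and they agree there at time $0$. This proves \eqref{C1}.

\smallskip{\it Weak estimate.} Let $W=\wt U-\wt V$, $a=F'(DV)$ and $E=E(\wt U,V)-E(\wt V,V)$. Then
\begin{equation}\label{lin}
(W_t,Y)+(aDW+E,DY)=0,\qquad\forall\,Y\in\cV .
\end{equation}
By \eqref{error} and \eqref{size}, the norm of $E$ in $L^{p'}((t_0,1)\times(0,R);dt\,d\varrho)$ is at most $C\eta^{1+\kappa}$.

Fix $t\in[t_6,1]$ and $\psi_1\in C_0^\infty(0,1)$ with $\|\psi_1\|_{C^8}\le1$. Let $\psi\in\cK(t)$ be given by Lemma \ref{l3.1}, and $\chi$ by \eqref{chi}. From \eqref{dual} and \eqref{lin} we get
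\[
|(W(t),\chi(t))-(W(t_0),\chi(t_0))|=\Big|\int_{t_0}^t(E,D\chi)\,ds\Big|\le C\eta^{1+\kappa}.
\]
By \eqref{sum},
\[
W(t_0)=W_0+K+(Z^1(t_0)-Z^1(0))-(Z^2(t_0)-Z^2(0)).
\]
Equation \eqref{weak}, and \eqref{energy} for the pair $(Z^i,0)$, give
\[
|(Z^i(t_0)-Z^i(0),\chi(t_0))|\le C\int_0^{t_0}\!\!\int_0^R|DZ^i|^{p-1}d\varrho\,ds\le C\eta^{1+\kappa}.
\]
Restricting $\psi$ to $[t_0,t_4]$ does not change $\chi(t_0)$ on $[0,r_4]$. So the choice of $K$ yields $|(W_0+K,\chi(t_0))|\le C\delta^{1+\gamma}$. As $\eta^{1+\kappa}\le\delta^{1+\gamma}$, we conclude that
\begin{equation}\label{weakest}
[W(t)]_t\le C\delta^{1+\gamma},\qquad t\in[t_6,1].
\end{equation}

\smallskip{\it Strong estimate.} Set $\lambda=\delta^{\gamma/(M+1)}$. Fix $i$ with $6\le i\le n-4$, and put
\[
I=[t_i,t_{i+4}],\qquad e_i=|W(t_i)|_2^2+\delta^{2+\gamma}.
\]
We have $|D\wt V|\ge|DV|$, because $\wt v=v$ for \eqref{PL} and $\wt v\ge v$ for \eqref{PM}. Hence \eqref{energy} gives $\int_I(aDW,DW)\,dt\le Ce_i$. By Lemma \ref{l2.3} and \eqref{weakest},
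\begin{equation}\label{inner}
\int_I\int_0^{\zeta(t)-\lambda}W^2d\varrho\,dt\le C\lambda e_i .
\end{equation}
Since $a\le C$ everywhere and $a\le C\lambda$ for $r\ge\zeta(t)-\lambda$, we also have $\int_I(aW,W)\,dt\le C\lambda e_i$. Furthermore, by \eqref{energy}, \eqref{GN} and H\"older's inequality,
\[
\int_I\int_{1/2}^R|E||W|\,d\varrho\,dt\le C\eta^{1+\kappa}\eta^{2(1+\kappa)/p}=C\eta^{2+2\kappa/p}=C\delta^{2+2\gamma}.
\]

Let $\xi$ increase linearly from $0$ to $1$ on $[r_{i+1},r_{i+2}]$ and be constant elsewhere. By \eqref{C1}, $\xi W(t_i)=0$. We take $Y=\xi W$ in \eqref{lin} and note that $(aDW+E)DW\ge0$, by the monotonicity of $F$. The preceding bounds give, for $t\in I$,
\begin{equation}\label{outer}
\int_0^R\xi W(t)^2d\varrho\le\frac C\tau\int_I\int_{1/2}^R(a|DW|+|E|)|W|\,d\varrho\,ds\le\frac C\tau\lambda^{1/2}e_i .
\end{equation}
If $t\ge t_{i+3}$, then $\zeta(t)-\lambda\ge r_{i+2}$, so the regions in \eqref{inner} and \eqref{outer} together cover $(0,R)$. We average over $[t_{i+3},t_{i+4}]$. Since $|W(t)|_2$ is nonincreasing,
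\[
|W(t_{i+4})|_2^2\le\frac C\tau\lambda^{1/2}e_i\le\lambda^{1/4}\big(|W(t_i)|_2^2+\delta^{2+\gamma}\big).
\]
We apply this $(n-6)/4$ times, starting from $|W(t_6)|_2\le C\eta$, and obtain
\[
|W(t_n)|_2^2\le C\delta^{(2N+3)\gamma}\eta^2+\delta^{2+\gamma}\le C\delta^{2+\gamma}.
\]
This implies \eqref{C2}.
\end{proof}

For \eqref{PL} the reference solution has not changed. For \eqref{PM} we must show that it is smooth again after it has absorbed the shell $g$.

\begin{claim}\label{c3}
In the case of \eqref{PM}, the function $F'(D\wt V)$ has the form \eqref{reg} on $[t_n,1]$, with smooth $\wt\alpha,\wt\zeta$. On this time interval,
\begin{gather}
0\le\wt\zeta-\zeta\le\delta^c,\qquad|(1-z)(\wt\alpha-\alpha)|\le\delta^c,\label{low}\\
\|\wt\alpha\|_{C^{14}}+\|\wt\zeta\|_{C^{14}}\le\tau^{-C}.\label{high}
\end{gather}
\end{claim}

\begin{proof}
Let $P=a/(m-1)$ and $\wt P$ be the pressures of $v$ and $\wt v$, and let $\wt\zeta(t)$ be the outer radius of $\supp\wt v(t)$. We have $\wt v\ge v$ and, by conservation of mass, $\int(\wt v(t)-v(t))dx\le C\eta$. By the interior H\"older estimate for bounded solutions \cite{DF}, $v(t)$ and $\wt v(t)$ have H\"older norms at most $\tau^{-C}$ for $t\ge\tau$, with an exponent depending only on $d$ and $m$. Together with \eqref{C1}, this gives
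\begin{equation}\label{P}
0\le\wt P-P\le\delta^c,\qquad0\le\wt\zeta-\zeta\le\delta^c\qquad\text{for }t\in[t_6,1].
\end{equation}

Fix $t_*\in[t_n,1]$. Put $x_*=(0,\dots,0,-\wt\zeta(t_*))$ and $s=\zeta'(t_*)\in[c,C]$. In the cylinder $t_*-\tau<t\le t_*$, $|x-x_*|<s\tau$, we get from \eqref{reg}, \eqref{close} and \eqref{P} that
\begin{gather*}
P=s\,(1+O(\tau))\,(\zeta(t)-|x|)_+,\\
\zeta(t)-|x|=s(t-t_*)+(x-x_*)_d+O(\tau^2).
\end{gather*}
By \eqref{P} again, the rescaled pressure $(s^2\tau)^{-1}\wt P(t_*+\tau t,x_*+s\tau x)$ satisfies the assumptions of Proposition \ref{p4.2} with $\sigma=C\tau$. So, at the points where $\wt P>0$ and $r>\wt\zeta(t)-c\tau$, we have $\wt P_r\le-c$, and the derivatives of $\wt P$ of order $j$ are bounded by $\tau^{-C_j}$, with $C_j=C_j(d,m)$. The pure time derivatives are estimated here from the equation.

Since $\wt P\ge P$, it follows that $\{\wt P(t)>0\}=B_{\wt\zeta(t)}$. By the implicit function theorem, the level sets $\{\wt P=\sigma\}$ are graphs over $t$ whose derivatives are bounded by powers of $1/\tau$, uniformly as $\sigma\to0$. Thus $\wt\zeta$ is smooth with such bounds, and $\wt P$ is smooth up to the free boundary. There the equation gives $\wt\zeta'=-\wt P_r$, which is the last relation in \eqref{reg}.

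Consider now a point with $r\le\wt\zeta(t)-c\tau$, and let $P_*\in[c\tau,C]$ be the value of $P$ there. Since $P$ is Lipschitz, \eqref{P} shows that $P_*/2\le\wt P\le2P_*$ in a backward cylinder of radius $c\tau$ and height $c\tau^2/P_*$. After rescaling, the equation is uniformly parabolic in this cylinder, and the classical interior estimates again bound the derivatives of order $j$ by $\tau^{-C_j}$.

Finally, $\wt\alpha$ is defined by
\[
(1-z)\,\wt\alpha(t,z)=(m-1)\,\wt\zeta(t)^{-2}\,\wt P\big(t,\wt\zeta(t)\sqrt z\big).
\]
A smooth even function of $r$ is a smooth function of $r^2$, and $j$ derivatives of the latter are controlled by $2j$ derivatives of the former. Division by $1-z$ costs one more derivative. This proves \eqref{high}. The bounds \eqref{low} follow from \eqref{P} and the Lipschitz continuity of $P$.
\end{proof}

\noindent{\it Proof of Theorem \ref{t4.1} (continued).} Let $\delta_{j+1}=\delta_j^{1+\gamma/4}$, and let $\tau_j,\eta_j$ correspond to $\delta_j$ by \eqref{param}. Put $T_0=0$ and $T_{j+1}=T_j+n\tau_j$. Since $\tau_j=\tau_0(1+\gamma/4)^{-j/3}$, we can choose $\delta_0$ so small that
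\[
\sup_jT_j\le\tfrac12,\qquad\sum_j2\eta_j\le\eps .
\]
Let $v^0=\cB$, and let $u^0$ be the solution with datum $\cB(0)+w$. Their profiles satisfy \eqref{H1} and \eqref{H2} with $t_0=0$ and $\delta=\delta_0$. For \eqref{PM}, this is where $\int w\,dx=0$ is used.

We obtain $(u^{j+1},v^{j+1})$ from $(u^j,v^j)$ by \eqref{new}, with $t_0=T_j$ and $\delta=\delta_j$. Step $j$ changes the data by at most $2\eta_j$, and only in $B_2\setminus B_1$, so the bound $|\cB(0)|_\infty+\frac12$ is preserved. Let us check by induction that the other hypotheses of the step are preserved too.

For \eqref{PL} we have $v^j=\cB$ for all $j$. For \eqref{PM}, let $\alpha_j,\zeta_j$ correspond to $v^j$. We interpolate between \eqref{low} at step $j$ and \eqref{high} at steps $j$ and $j-1$ (or the smoothness of $\alpha_0,\zeta_0$ if $j=0$). On $[T_{j+1},1]$ this gives
\begin{gather*}
\|\alpha_{j+1}-\alpha_j\|_{C^{12}}\le C\|(1-z)(\alpha_{j+1}-\alpha_j)\|_{C^{13}}\le\delta_j^c\,\tau_j^{-C},\\
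\|\zeta_{j+1}-\zeta_j\|_{C^{12}}\le\delta_j^c\,\tau_j^{-C}.
\end{gather*}
If $\delta_0$ is small, the sum of all these bounds is less than $\eps_0$. Hence $V^{j+1}$ is regular on $[T_{j+1},1]$.

For both equations,
\[
\zeta_j(T_{j+1})+\delta_j^c\le\zeta_{j+1}(T_{j+1}+\tau_{j+1}).
\]
So \eqref{C1} and \eqref{C2} give \eqref{H1} and \eqref{H2} for the next step, and the induction is complete.

The data $u^j(0)$ and $v^j(0)$ converge uniformly, and also in the Lipschitz norm in the case of \eqref{PL}. Their limits are admissible. Let $u,v$ be the corresponding solutions. Their data are as stated in (i) and (ii), and $v$ does not depend on $w$. By \eqref{energy}, for every $j$,
\[
|U(\tfrac12)-V(\tfrac12)|_2\le|U(0)-U^j(0)|_2+\delta_j+|V^j(0)-V(0)|_2 .
\]
The right-hand side tends to zero, so $u(\frac12)=v(\frac12)$. Forward uniqueness completes the proof.\qed

\section{Backward nonuniqueness for probability densities}\label{s5}

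For \eqref{PL}, the solutions of Theorem \ref{t4.1} may change sign. Since that equation is invariant under the addition of constants, they can be placed on a plateau. This leads to our main result.

\begin{theorem}\label{t5.1}
Let $d\ge1$, $p>2$, $m>1$ and $T>0$. For each of the problems \eqref{PL} and \eqref{PM} there are pairwise distinct, continuous, radial probability densities $u_0^\sigma$, $\sigma\in[0,1]$, supported in a common ball, whose solutions satisfy
\[
u^\sigma(t)=u^{\sigma'}(t),\qquad\forall\,t\ge T,\ \ \forall\,\sigma,\sigma'\in[0,1].
\]
In the case of \eqref{PL}, the densities $u_0^\sigma$ are Lipschitz.
\end{theorem}

\begin{proof}
We use Theorem \ref{t4.1} with $\eps=\frac14$. Choose a radial $w\in C_0^\infty(B_{1/2})$, $w\not\equiv0$, with zero integral, and so small that $|w|_\infty\le\delta_0$ and $|w|\le\cB(0)$. Part (ii), applied to $\sigma w$, gives solutions $u^\sigma$ whose data are distinct in $B_1$ and which coincide for $t\ge\frac12$. For \eqref{PM} they are nonnegative.

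For \eqref{PL}, let $\phi$ be the solution whose datum is radial, Lipschitz and compactly supported, takes values in $[0,1]$, and equals $1$ on $B_\rho$. Comparing $1-\phi$ with \eqref{barrier}, we see that $\phi=1$ on $[0,1]\times B_R$ if $\rho$ is large. Then $\nabla\phi$ and $\nabla u^\sigma$ have disjoint supports for $t\le1$, so $\phi+u^\sigma$ solves \eqref{PL} on this time interval. The data $\phi(0)+u^\sigma(0)$ are nonnegative and Lipschitz. Their solutions coincide at $t=\frac12$, hence at all later times.

In both cases, conservation of mass shows that all members of the family have the same mass. The scaling
\[
u\mapsto\Lambda\,u(\Lambda^{p-2}\lambda^kt,\lambda x),\qquad\Lambda,\lambda>0,
\]
preserves the equation and multiplies the mass by $\Lambda\lambda^{-d}$. We choose $\Lambda$ and $\lambda$ so that the mass becomes $1$ and $\Lambda^{p-2}\lambda^kT=\frac12$.
\end{proof}

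The law of a Brownian motion at any given time determines its initial law. The processes attached to \eqref{PL} and \eqref{PM} do not share this property.

\begin{corollary}\label{c5.2}
Let $d\ge1$, $T>0$ and $p\ge4$. There are probabilistically weak solutions $X^\sigma$, $\sigma\in[0,1]$, to \eqref{MV} with pairwise distinct initial laws such that, for every $t\ge T$, the law of $X^\sigma(t)$ does not depend on $\sigma$. For every $m>1$, the same is true for the equation
\[
dX(t)=\sqrt2\,u(t,X(t))^{\frac{m-1}2}d\mathcal W(t),\qquad\mathcal L_{X(t)}=u(t,x)dx .
\]
\end{corollary}

\begin{proof}
By \cite[Theorem 4.1]{BR}, if $p\ge4$ and $u_0$ is a Lipschitz probability density with compact support, then the solution to \eqref{PL} is the curve of time marginals of a weak solution to \eqref{MV}. For \eqref{PM} the coefficient $u^{m-1}$ is bounded, and the corresponding statement follows from the superposition principle \cite[Theorem 2.5]{T}, as in \cite[Section 2]{BR20}. We apply these results to the solutions of Theorem \ref{t5.1}.
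\end{proof}

\end{document}
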